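\documentclass[a4paper,11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coroll}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Er}{\mathcal{E}}
\newcommand{\Fr}{\mathcal{F}}
\newcommand{\Ar}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\Large Transience of the loop contracting random walk\\ and minimal spanning arborescence in dimension two}

\vspace{1cm}

\begin{minipage}{14cm}
\footnotesize
We prove that the loop contracting random walk of Ray and Sen is almost surely transient on $\Z^2$, although the simple random walk is recurrent. We deduce that the wired minimal spanning arborescence of $\Z^2$ with exponential weights exists, and we show that it is a single tree with one end.
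\end{minipage}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

The minimal spanning tree for i.i.d.\ continuous weights has an infinite volume limit on every locally finite graph, by monotonicity, and this limit can be studied through percolation (cf.~\cite{Alexander,LPS}). When the two orientations of each edge receive independent weights, the corresponding optimizer is the minimal spanning arborescence. The monotonicity and the link with percolation are then lost, and the existence of a limit becomes a problem in itself.

This problem was raised by Ray and Sen~\cite{RaySen}. From the algorithm of Chu and Liu~\cite{ChuLiu}, Edmonds~\cite{Edmonds} and Bock~\cite{Bock} they derived the loop contracting random walk, which moves like a simple random walk but shrinks every loop it closes to a point. They showed that the wired limit exists for exponential weights as soon as this walk is transient. They proved transience on bounded subdivisions of transient trees without vertices of degree two, and on supercritical Galton--Watson trees. Assuming transience, they also proved that the components have one end on nonamenable unimodular graphs. The later papers~\cite{BagchiRay,BFK} deal with the complete graph. Transience is obtained in~\cite{RaySen} by comparison with the simple random walk, and such a comparison gives nothing on $\Z^2$. To our knowledge, neither the type of the walk nor the existence of the limit was known there.

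We settle both questions: on $\Z^2$ the loop contracting random walk is \emph{transient}, and the limit exists. We prove moreover that the limit is connected and has one end.

Our starting point is the quotienting method that Tournier~\cite{Tournier} devised for Dirichlet environments. He follows the most likely exit edges until they form a strongly connected set, contracts this set, and compares the quotient with a new Dirichlet environment, at a cost governed by the total parameter $\beta$ of the edges leaving the set. Exponential weights are a limit of that model, since $-\eps\ln W$ tends in law to an exponential variable when $W$ is a gamma variable of parameter $\eps\to0$. In this limit the comparison is an identity, and each contracted set, which we call a trap, costs a factor $1/\beta$.

We draw two consequences from this identity. First, once the traps are contracted, the minimal arborescence is a \emph{uniform} spanning tree, so that escape probabilities are averages of effective conductances. Second, the cycles of the contracted graph can be counted by the probability that they become traps in turn. In the plane, this shows that resistance cannot accumulate without creating large traps, which lower the resistance at all later scales.

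Section~\ref{sec:def} gives the definitions and the results. Transience and the existence of the limit are proved in Section~\ref{sec:proof}, and the geometry of the limit is the subject of Section~\ref{sec:ends}.

\section{Definitions and statement of the results}\label{sec:def}

\subsection{Spanning trees and networks}\label{sec:net}

We shall use the following classical facts, for which we refer to~\cite{LyonsPeres} and~\cite{Chaiken}. Let $H$ be a finite connected undirected multigraph with unit conductances, and let $\tau(H)$ be its number of spanning trees. A {\bf 2-forest} is a spanning forest with two components. A {\bf unicycle} is a connected spanning subgraph with exactly one cycle.
\begin{description}
\item[(Dirichlet)] The effective conductance between two vertices $x,y$ is the minimum of $\sum_e|\nabla g(e)|^2$ over the functions $g$ with $g(x)=1$ and $g(y)=0$. The minimizer is unique.
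\item[(Wilson)] In a uniform spanning tree, the last edge of the path from $x$ to $y$ has the law of the edge through which a simple random walk from $x$ first reaches $y$.
\item[(Kirchhoff)] Let $u$ be the potential of the unit current from $x$ to $y$, with $u(y)=0$. Then $\tau(H)u(z)$ is the number of 2-forests having $x$ and $z$ in one component and $y$ in the other.
\item[(Duality)] Let $H$ be drawn on the sphere. Map a subgraph to the set of dual edges that do not cross it. This is a bijection from the spanning trees of $H$ to those of its dual, and from the unicycles of $H$ to the 2-forests of its dual. The cycle of a unicycle separates the two dual components.
\end{description}

\subsection{Definition of the model}

Let $E$ be the set of directed nearest-neighbour edges of $\Z^2$. An edge $e$ has tail $\underline e$ and head $\overline e$. Under $\bP$, the {\bf weights} $(U_e)_{e\in E}$ are independent exponential variables of mean~1. We discard the null event on which they are linearly dependent over $\mathbb Q$, so that all the minimizers below are unique. For a finite set $A\subset\Z^2$, let
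$$\partial_EA=\{e\in E:\underline e\in A,\ \overline e\notin A\},\qquad \beta_A=|\partial_EA|.$$

An {\bf arborescence} of a finite set $K\subset\Z^2$ is a choice of one edge with tail $x$ for each $x\in K$, containing no directed cycle. The {\bf minimal spanning arborescence} $T_K$ is the one with least total weight. Following $T_K$ from a vertex $x$, one stops at a vertex of $K^c$, which is $x$ itself if $x\notin K$. If this vertex belongs to $S$, we say that $T_K$ {\bf leads} $x$ to $S$.

The {\bf loop contracting random walk} from the origin $o$ is a Markov chain on the lists $(B_0,\ldots,B_k)$ of disjoint finite sets, started at $(\{o\})$. At each step an edge $e$ is chosen uniformly in $\partial_EB_k$. If $\overline e$ is in none of the sets, $\{\overline e\}$ is appended to the list. If $\overline e\in B_i$, the sets $B_i,\ldots,B_k$ are replaced by their union. The walk is {\bf transient} if each vertex belongs to the last set of the list at finitely many times only. The list then converges to an infinite path of finite sets.

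\subsection{Transience and infinite volume limit}

\begin{thm}\label{thm:main}
The loop contracting random walk on $\Z^2$ is almost surely transient.
\end{thm}

\begin{coroll}\label{cor:limit}
The wired minimal spanning arborescence of $\Z^2$ exists. More precisely, there is almost surely a set $T\subset E$ with the following property: for every $x\in\Z^2$ there is a finite set $A\ni x$ such that $T$ and $T_K$ have the same edge with tail $x$ for all finite $K\supset A$.
\end{coroll}

\subsection*{Geometry of the limit}

\begin{thm}\label{thm:ends}
Almost surely, $T$ is connected and has one end. In other words, the paths of $T$ issued from any two vertices merge, and each vertex lies on the paths of finitely many vertices.
\end{thm}

\section{Proof of the main result}\label{sec:proof}

We begin with an outline. The sets formed by the walk belong to a nested family of traps, defined from the weights, and we must show that $o$ lies in finitely many of them. The probability that $\{o\}$ is the only one is computed from the effective conductance between $o$ and the boundary of a large box, once the traps avoiding $o$ are contracted.

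An edge surrounded by a trap costs no resistance. Hence, if $p$ is the probability that a given face is not yet surrounded at some scale, each later dyadic annulus has resistance at most of order $p$. We have no direct bound on the decay of $p$. Instead, Proposition~\ref{prop:key} shows that, however many scales $p$ needs in order to be halved, the \emph{total} resistance of these scales is of order $p$ with probability bounded below. Summing over the successive halvings gives a finite resistance. A martingale argument then turns positive probability into probability one.

\subsection*{Traps and quotient graphs}

\begin{definition}
A {\bf nest} is either a single vertex, or a cyclic sequence $h=(h_1,e_1,\ldots,h_r,e_r)$, $r\geq2$, where the $h_i$ are nests with disjoint vertex sets and the edge $e_i$ goes from $h_i$ to $h_{i+1}$ (with $h_{r+1}=h_1$). The vertex set of $h$ is the union of those of the $h_i$, and is also denoted by $h$. We call $h$ the {\bf parent} of the $h_i$. The {\bf subnests} of $h$ are $h$ and the subnests of the $h_i$.
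\end{definition}

We define recursively which nests are {\bf traps}, together with {\bf reduced weights} $(U^h_e)_{e\in\partial_Eh}$ for each trap $h$. The least of these is denoted by $y_h$, and the edge achieving it is the {\bf exit} $e(h)$. A vertex is a trap, with $U^h_e=U_e$. A nest $h=(h_1,e_1,\ldots,h_r,e_r)$ is a trap if each $h_i$ is a trap with exit $e_i$, and then
$$U^h_e=U^{h_i}_e-y_{h_i}\qquad\mbox{for }e\in\partial_Eh\cap\partial_Eh_i.$$
These are the sets contracted by the algorithm of Chu, Liu, Edmonds and Bock. The next two lemmas are classical, and we prove them in the form we need.

\begin{lemma}\label{lem:nested}
If two traps have a common vertex, one of them is a subnest of the other.
\end{lemma}

\begin{proof}
Suppose that this fails for $h$ and $h'$. Their maximal common subnests partition $h\cap h'$. Each of them has a parent in $h$ and a parent in $h'$, so the head of its exit lies in $h\cap h'$. Some of them, say $k_1,\ldots,k_r$, therefore form a cycle through their exits.

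Choose $i$ so that the parent of $k_i$ in $h$ has the fewest vertices. This parent contains the head of $e(k_i)$, hence it strictly contains $k_{i+1}$, and by minimality it is the parent of $k_{i+1}$. Going around the cycle, we find that it equals $(k_1,e(k_1),\ldots,k_r,e(k_r))$. The same holds in $h'$, which contradicts the maximality of the $k_i$.
\end{proof}

In particular a trap is determined by its vertex set, and a trap strictly containing a trap $h$ contains the head of $e(h)$. A {\bf tiling} of a finite set $K$ is a set of nests, called tiles, whose vertex sets partition $K$. The maximal traps contained in $K$ form a tiling $\Pi_K$. It determines all the traps contained in $K$, and depends only on the weights of the edges with tail in $K$.

A tiling of $K$ by traps is equal to $\Pi_K$ if and only if no cycle of tiles is formed by their exits. Indeed, such a cycle is a larger trap in $K$. Conversely, by Lemma~\ref{lem:nested}, a smallest trap in $K$ that is not contained in a tile is such a cycle.

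\begin{lemma}\label{lem:edmonds}
The arborescence $T_K$ consists, for each $h\in\Pi_K$, of the edge $e(h)$ and of a spanning tree of $h$ directed towards the tail of $e(h)$. This tree depends only on $h$ and $e(h)$.
\end{lemma}

\begin{proof}
Define a spanning tree $T(h,x)$ of a nest $h$, directed towards $x\in h$, as follows. It is empty if $h$ is a vertex. If $h=(h_1,e_1,\ldots,h_r,e_r)$ and $x\in h_j$, it is the union of $T(h_j,x)$ and of the sets $T(h_i,\underline{e_i})\cup\{e_i\}$, $i\neq j$. The union over $h\in\Pi_K$ of the sets $T(h,\underline{e(h)})\cup\{e(h)\}$ is an arborescence, and it leaves each trap contained in $K$ exactly once.

As reduced weights are nonnegative, every edge $e$ satisfies $U_e\geq\sum y_k$, where the sum runs over the traps $k\subset K$ with $e\in\partial_Ek$. Equality holds if $e$ is the exit of a trap in $K$. Every arborescence leaves each trap $k\subset K$ at least once, so its weight is at least $\sum_{k\subset K}y_k$. The one we built has exactly this weight.
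\end{proof}

\begin{lemma}\label{lem:chain}
Let $S\subset K$, and let $h_1,\ldots,h_r$ ($r\geq1$) be disjoint traps contained in $K$ such that the head of $e(h_i)$ is in $h_{i+1}$ for $i<r$. If $h_r$ meets $S$, then $T_{K\setminus S}$ leads every vertex of $h_1$ to $S$.
\end{lemma}

\begin{proof}
We may assume that $h_r$ is the first of these traps to meet $S$. A trap strictly containing $h_i$, $i<r$, strictly contains $h_{i+1}$, and hence $h_r$. Thus $h_1,\ldots,h_{r-1}$ belong to $\Pi_{K\setminus S}$, and the path reaches $h_r$. The tiles of $\Pi_{K\setminus S}$ that meet $h_r$ are strictly contained in it, so the heads of their exits are in $h_r$. The path therefore stops in $h_r\cap S$.
\end{proof}

We now compute the law of the quotient. Set $w(h)=1$ if $h$ is a vertex, and recursively
$$\rho(h)=\frac{w(h)}{\beta_h},\qquad w(h_1,e_1,\ldots,h_r,e_r)=\prod_{i=1}^r\rho(h_i).$$
For a tiling $\pi$ of $K$, let $\rho(\pi)=\prod_{h\in\pi}\rho(h)$. Let $G_\pi$ be the undirected multigraph obtained from $\Z^2$ by contracting each tile to a vertex, identifying $K^c$ to a vertex $\partial$, and deleting the loops.

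\begin{prop}\label{prop:ust}
\begin{enumerate}
\item[(i)] A nest $h$ is a trap with probability $w(h)$. Given this event, its reduced weights and the weights of the edges with tail outside $h$ are independent exponential variables of mean~1.
\item[(ii)] For every tiling $\pi$ of $K$ and every spanning tree of $G_\pi$ directed towards $\partial$, the probability that $\Pi_K=\pi$ and that the exits of the tiles form this tree is $\rho(\pi)$.
\end{enumerate}
In particular $\bP(\Pi_K=\pi)=\rho(\pi)\tau(G_\pi)$, and given $\Pi_K$ the exits form a uniform spanning tree of~$G_{\Pi_K}$.
\end{prop}

\begin{proof}
We prove (i) by induction. The nests $h_1,\ldots,h_r$ involve disjoint sets of weights. Given that $h_i$ is a trap, its exit is $e_i$ with probability $1/\beta_{h_i}$. By lack of memory, its other reduced weights then exceed $y_{h_i}$ by independent exponential variables. This gives (i). The event in (ii) says exactly that each tile is a trap with a prescribed exit, since these exits form no cycle. Its probability is therefore $\rho(\pi)$.
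\end{proof}

Part (i) is the exact counterpart of the quotienting lemma of~\cite{Tournier}. This use of the lack of memory along the algorithm appears in~\cite{RaySen} and~\cite{Struminsky}.

Let $S,S'$ be disjoint nonempty sets, one of them finite, such that $L=(S\cup S')^c$ is finite. Denote by $N(S,S')$ the number of edges with tail in $S$ whose head is led to $S'$ by $T_L$. Denote by $R(S,S')$ the effective resistance between $S$ and $S'$ in $\Z^2$ after contracting the tiles of $\Pi_L$. By Proposition~\ref{prop:ust} and (Wilson), the conditional probability that $T_L$ leads a vertex to $S'$ is the harmonic function of this network equal to 0 on $S$ and 1 on $S'$. Its total current gives
\begin{equation}\label{eqn:conduct}
\bE[N(S,S')\,|\,\Pi_L]=\frac1{R(S,S')}=\bE[N(S',S)\,|\,\Pi_L].
\end{equation}

A trap $h\subset K$ belongs to $\Pi_K$ if and only if $T_{K\setminus h}$ leads the head of $e(h)$ to $K^c$. Indeed, a return to $h$ closes a cycle of traps in $K$. Conversely, if $h$ has a parent in $K$, Lemma~\ref{lem:chain} applied to this parent forces a return to $h$. Hence
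\begin{equation}\label{eqn:escape}
\bP(h\in\Pi_K\,|\,h\mbox{ is a trap})=\frac{\varphi_K(h)}{\beta_h},\qquad\mbox{where }\varphi_K(h)=\bE[N(h,K^c)]=\bE\Big[\frac1{R(h,K^c)}\Big].
\end{equation}

\subsection*{Resistance creates traps}

Let $Q_k=\{-k+1,\ldots,k\}^2$ and $\Lambda_a=Q_{2^a}$. We identify the face $z+[0,1]^2$ with $z\in\Z^2$, so that these boxes are centred at the face $0$, and we write $|z|$ for the supremum norm. A set of vertices {\bf surrounds} a face if it contains a circuit of the undirected lattice having this face in its interior.

The face $z$ is {\bf $s$-open} if no trap contained in $z+\Lambda_s$ surrounds it. Let $\Er_s$ be the event that the face $0$ is $s$-open, and let $p_s=\bP(\Er_s)$. The events $\Er_s$ decrease. Moreover $p_s>0$, because all the exits of the vertices of $\Lambda_s$ may point in the same direction. For $a<c$ and $t>0$, set
$$R_{a,c}=R(\Lambda_a,\Z^2\setminus\Lambda_c),\qquad\sigma(a,t)=\inf\{c>a:R_{a,c}>t\}.$$
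The event $\{\sigma(a,t)=c\}$ is determined by the traps contained in $\Lambda_c\setminus\Lambda_a$.

\begin{prop}\label{prop:key}
For all integers $b>a\geq2$ and all $t>0$,
$$\bP(\sigma(a,t)\leq b)\leq1-\frac{p_b}{p_{a-2}}+14\sqrt{\frac{p_{a-2}}{t}}.$$
\end{prop}

Fix $a$ and $t$, and write $m=2^{a-2}$, $p=p_{a-2}$, $\sigma=\sigma(a,t)$. Let $\Ar$ be the set of faces with $2m\leq|z|\leq3m$, and let $Y$ be the number of $(a-2)$-open faces in $\Ar$. For $z\in\Ar$, the box $z+\Lambda_{a-2}$ lies in $\Lambda_a\setminus\Lambda_{a-2}$. Thus $Y$ is independent of $\Er_{a-2}$, and
\begin{equation}\label{eqn:Y}
\bE[Y;\Er_{a-2}]\leq49m^2p^2.
\end{equation}

Fix also $c>a$ and let $K=\Lambda_c$. The tiling $\Pi_K$ determines $Y$ and the event $\Er_c\cap\{\sigma=c\}$. Call a tiling $\pi$ of $K$ {\bf admissible} if this event holds when $\Pi_K=\pi$. We consider two families of unicycles of $G_\pi$:
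\begin{itemize}
\item $\mathcal U_1(\pi)$: the cycle passes through $\partial$ and through a tile that meets $\Lambda_a$;
\item $\mathcal U_2(\pi)$: the cycle avoids $\partial$, and the union of its tiles surrounds the face $0$ and meets $\Lambda_a\setminus\Lambda_{a-2}$.
\end{itemize}
We first bound their number from below. As in~\cite{Kenyon}, unicycles around a face are counted by a potential on the dual graph.

\begin{lemma}\label{lem:lower}
If $\pi$ is admissible, then $Y\geq1$ and $\displaystyle|\mathcal U_1(\pi)|+|\mathcal U_2(\pi)|\geq\frac{m^2}{2Y}\,\tau(G_\pi)$.
\end{lemma}

\begin{proof}
Let $H$ be the planar graph obtained from $\Z^2$ by identifying $K^c$ to $\partial$ and deleting the loops. Its dual is the grid of faces $\{|z|\leq2^c\}$. Choose a spanning tree in each tile, let $F$ be the union of these trees, and let $D$ be the grid without the edges that cross $F$. By (Duality), the spanning trees and the 2-forests of $D$ correspond to the spanning trees and the unicycles of $H$ that contain $F$. In particular $D$ is connected and $\tau(D)=\tau(G_\pi)$. Fix a face $z_\infty$ with $|z_\infty|=2^c$, and let $u$ be the potential of the unit current from $0$ to $z_\infty$ in $D$.

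Consider a 2-forest of $D$ separating $0$ from $z_\infty$, and the cycle $\gamma$ of its dual unicycle. Either $\gamma$ passes through $\partial$, or it is a circuit around the face $0$. As no tile surrounds this face, $\gamma$ is not contained in a tile. So the unicycle has no edge outside $F$ with both ends in the same tile, and contracting $F$ turns it into a unicycle of $G_\pi$. This correspondence is injective. If the 2-forest also separates two faces of $\Ar$, then $\gamma$ crosses a path of faces joining them in $\Ar$. In that case $\gamma$ has a vertex in $\Lambda_a\setminus\Lambda_{a-2}$, and the unicycle belongs to $\mathcal U_1(\pi)\cup\mathcal U_2(\pi)$. By (Kirchhoff),
\begin{equation}\label{eqn:osc}
|\mathcal U_1(\pi)|+|\mathcal U_2(\pi)|\geq\tau(G_\pi)\big(\max_\Ar u-\min_\Ar u\big).
\end{equation}

Next we locate the current. Take an edge of $D$ crossing an edge with both ends in one tile. By the previous paragraph, its endpoints are in the same component of every 2-forest separating $0$ from $z_\infty$, so it carries no current. Hence no current crosses a circuit contained in a tile. Neither $0$ nor $z_\infty$ is inside such a circuit, so the current also vanishes in its interior. Let $I$ be the set of edges of $D$ that join two faces of $\Ar$ and carry a nonzero current. These edges join $(a-2)$-open faces, so $|I|\leq2Y$.

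For $2m<k\leq3m$, a net current 1 passes from $\{|z|=k-1\}$ to $\{|z|=k\}$. Therefore
$$m^2\leq\Big(\sum_{e\in I}|\nabla u(e)|\Big)^2\leq2Y\sum_{e\in I}|\nabla u(e)|^2.$$
On the other hand, for each $\lambda$, the sum of $|\nabla u|$ over the edges joining $\{u>\lambda\}$ to $\{u\leq\lambda\}$ is at most 1. Integrating over $\lambda\in[\min_\Ar u,\max_\Ar u]$ gives $\sum_{e\in I}|\nabla u(e)|^2\leq\max_\Ar u-\min_\Ar u$. We conclude by~(\ref{eqn:osc}).
\end{proof}

For the upper bound, we read each unicycle as an event for the weights. Write $N=N(K^c,\Lambda_a)$.

\begin{lemma}\label{lem:upper}
For $j=1,2$, $\displaystyle\sum_{\pi\ \mathrm{admissible}}\rho(\pi)\,|\mathcal U_j(\pi)|\leq\bE[N;\Er_{a-2},\sigma=c]$.
\end{lemma}

\begin{proof}
To each pair made of an admissible $\pi$ and a unicycle in $\mathcal U_j(\pi)$, we attach an edge $e$ from $K^c$ to $K$ and an event of probability $\rho(\pi)$. It is enough to check two properties:
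\begin{enumerate}
\item[(a)] on this event, $\Er_{a-2}$ holds, $\sigma=c$, and $e$ is counted by $N$;
\item[(b)] distinct pairs with the same edge $e$ have disjoint events.
\end{enumerate}

Let $j=1$. Take for $e$ one of the two edges of the cycle at $\partial$, directed away from $\partial$. Removing it leaves a spanning tree of $G_\pi$. The event is that $\Pi_K=\pi$ and that the exits form this tree. Its probability is $\rho(\pi)$ by Proposition~\ref{prop:ust}, and (b) is clear. Starting from $\overline e$, the exits follow the cycle and reach a tile that meets $\Lambda_a$. So (a) follows from Lemma~\ref{lem:chain} and admissibility.

Let $j=2$. Choose an orientation of the cycle. Its tiles and its edges then form a nest $h$. The other tiles form a tiling $\pi'$ of $K\setminus h$, and by the definition of $w$,
$$\rho(\pi)=w(h)\rho(\pi').$$
Take for $e$ the first edge of the path from $\partial$ to the cycle in the unicycle. Removing $e$ and the edges of the cycle leaves a forest, which we direct towards $h\cup K^c$. It is a spanning tree of $G_{\pi'}$, and it leads $\overline e$ to $h$. The event is that $h$ is a trap, that $\Pi_{K\setminus h}=\pi'$, and that the exits of the tiles of $\pi'$ form this forest. By Proposition~\ref{prop:ust}, its probability is $\rho(\pi)$.

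On this event, by Lemma~\ref{lem:nested}, the traps in $K$ are the subnests of the tiles of $\pi$, together with traps containing $h$. Since $h$ meets $\Lambda_a\setminus\Lambda_{a-2}$, the latter lie neither in $\Lambda_{a-2}$ nor in $K\setminus\Lambda_a$. These two regions thus contain the same traps as when $\Pi_K=\pi$, so $\Er_{a-2}$ holds and $\sigma=c$. Lemma~\ref{lem:chain} shows that $e$ is counted by $N$, which completes (a).

Finally, $h$ surrounds the face $0$ and no tile of $\pi$ does. So $h$ is the smallest trap in $K$ surrounding this face. The weights therefore determine $h$, then $\pi$ and the forest. Together with $e$, these give back the unicycle, and (b) follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Multiply the inequality of Lemma~\ref{lem:lower} by $\rho(\pi)$ and sum over the admissible tilings. Proposition~\ref{prop:ust} and Lemma~\ref{lem:upper} give
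$$\frac{m^2}2\,\bE\Big[\frac1Y;\Er_c,\sigma=c\Big]\leq2\,\bE[N;\Er_{a-2},\sigma=c]=2p\,\bE\Big[\frac1{R_{a,c}};\sigma=c\Big]\leq\frac{2p}t\,\bP(\sigma=c).$$
For the equality we used~(\ref{eqn:conduct}), and the fact that $N$ and $\{\sigma=c\}$ depend only on edges with tail in $\Lambda_c\setminus\Lambda_a$. Summing over $a<c\leq b$, and using $\Er_b\subset\Er_c$, we get $\bE[1/Y;\Er_b,\sigma\leq b]\leq4p/(m^2t)$. By~(\ref{eqn:Y}) and the Cauchy--Schwarz inequality,
$$\bP(\Er_b,\sigma\leq b)\leq14\,p\sqrt{p/t}.$$
As $\sigma$ is independent of $\Er_{a-2}$,
$$p\,\bP(\sigma\leq b)=\bP(\Er_{a-2},\sigma\leq b)\leq p-p_b+14\,p\sqrt{p/t}.\qedhere$$
\end{proof}

\subsection*{Summation over the scales}

\begin{prop}\label{prop:finite}
Almost surely, $\sup_{b\geq2}R(\{o\},\Z^2\setminus\Lambda_b)<\infty$.
\end{prop}

\begin{proof}
For $i\geq0$, set
$$s_i=\inf\{s\geq0:p_s\leq2^{-i}\},\qquad a_i=s_i+2i+2,\qquad t_i=56^2\,2^{-i}.$$
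Thus $a_0=2$. For each $i$ with $s_i<\infty$, the $i$-th {\bf period} is the set of integers in $[a_i,a_{i+1})$. The periods partition $\{2,3,\ldots\}$, and one of them may be infinite. Below, $i$ runs over the indices with $s_i<\infty$. By Proposition~\ref{prop:key},
\begin{equation}\label{eqn:34}
\bP(\sigma(a,t_i)<s_{i+1})\leq\frac12+\frac14\qquad\mbox{for all }a\geq a_i.
\end{equation}

\emph{Marked scales.} In the $i$-th period, mark the scale $b_0=a_i$, then the scales $b_{j+1}=\sigma(b_j,t_i)$ as long as they are less than $s_{i+1}$. Mark also all the scales of the period that are at least $s_{i+1}$; there are at most $2i+4$ of these. By construction:
\begin{equation}\label{eqn:marked}
\mbox{if $a$ is marked in period $i$, $c>a$, and no scale in $(a,c]$ is marked, then }R_{a,c}\leq t_i.
\end{equation}
The event $\{b_j=a\}$ depends on edges with tail in $\Lambda_a$, so it is independent of $\sigma(a,t_i)$. By~(\ref{eqn:34}), the number $M_i$ of marked scales in period $i$ has mean at most $2i+8$. Hence
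\begin{equation}\label{eqn:M}
\sum_iM_i\,2^{-i/2}<\infty\qquad\mbox{almost surely.}
\end{equation}

\emph{Density of open faces.} For $a\geq a_i$, let $W_{a,i}$ be the number of faces $z$ with $|z|\leq2^{a+1}$ that are $s_i$-open or satisfy $|z|\leq2^{s_i}$. Its mean is at most $26\cdot2^{-i}4^a$. Faces at distance at least $2^{s_i+1}$ are $s_i$-open independently, so its variance is at most $400\cdot4^{a+s_i}$. Therefore
$$\bP(W_{a,i}>27\cdot2^{-i}4^a)\leq400\cdot4^{s_i+i-a},$$
which is summable over $i$ and $a\geq a_i$. By the Borel--Cantelli lemma, there is an almost surely finite $\Gamma$ such that
\begin{equation}\label{eqn:W}
W_{a,i}\leq\Gamma\,2^{-i}4^a\qquad\mbox{for all $i$ and all }a\geq a_i.
\end{equation}

\emph{Lengths.} The rest of the proof is deterministic, and is an extremal length argument in the sense of Duffin~\cite{Duffin}. Fix $b\geq2$ and let $R=R(\{o\},\Z^2\setminus\Lambda_b)$. Let $g$ be the corresponding minimizer in (Dirichlet). We view it as a function on $\Z^2$ that is constant on each trap contained in $\Lambda_b\setminus\{o\}$. Give each undirected edge the length $\ell(e)=\sqrt R\,|\nabla g(e)|$. Then $\sum_e\ell(e)^2=1$, and every path from $o$ to $\Z^2\setminus\Lambda_b$ has length at least $\sqrt R$. We shall build a short path from two kinds of pieces.

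\emph{Crossings.} For $a<c\leq b$, there is a path from $\Lambda_a$ to $\Z^2\setminus\Lambda_c$ of length at most $\sqrt{R_{a,c}}$. Indeed, let $d$ be the $\ell$-distance between these two sets. The distance to $\Lambda_a$, truncated at $d$, has energy at most 1. It is constant on each trap in $\Lambda_c\setminus\Lambda_a$, since traps are connected. Thus $d^2/R_{a,c}\leq1$.

\emph{Frames.} For $2^{a-2}<k\leq2^{a-1}$, consider the union of the boundary circuits of $Q_k$ and $Q_{4k}$ and of the horizontal segment of $Q_{4k}$ at height $k$. This connected subgraph of $\Lambda_{a+1}$ is called a frame of scale $a$. An edge belongs to at most two of these $2^{a-2}$ frames. By averaging and the Cauchy--Schwarz inequality, the shortest frame has length at most $2^{3-a}\sqrt{n_a}$, where $n_a$ is the number of edges of $\Lambda_{a+1}$ with positive length. This bound never exceeds 46.

Suppose that $a\leq b-2$ belongs to period $i$, and let $z$ be a face with $|z|\leq2^{a+1}$ that is not counted by $W_{a,i}$. It is inside a circuit of a trap contained in $z+\Lambda_{s_i}\subset\Lambda_b\setminus\{o\}$. The function $g$ is constant on this circuit. Each tile of $\Pi_{\Lambda_b\setminus\{o\}}$ contains the circuit or lies on one side of it. By minimality of the energy, $g$ is therefore constant in the interior as well, and the four sides of $z$ have length zero. Hence $n_a\leq2W_{a,i}$. By~(\ref{eqn:W}), the shortest frame of scale $a$ has length at most $12\sqrt\Gamma\,2^{-i/2}$.

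\emph{Conclusion.} For each marked scale $a\leq b$, take the shortest frame of scale $a$. Let $c\in[a,b]$ be the largest integer such that no scale in $(a,c]$ is marked. If $c>a$, take also a shortest path from $\Lambda_a$ to $\Z^2\setminus\Lambda_c$. By~(\ref{eqn:marked}), its length is at most $\sqrt{t_i}$ if $a$ is in period $i$. This path meets the outer circuit of every frame of scale $a$, and the inner circuit of every frame of scale $c+1$. Besides, any two frames of consecutive scales meet.

The union of the chosen pieces is thus connected, and it reaches $\Z^2\setminus\Lambda_b$. The frame of scale 2 contains a neighbour of $o$. Counting separately the edge to this neighbour and the frames of scales $b-1$ and $b$, we obtain
$$\sqrt R\leq93+(56+12\sqrt\Gamma)\sum_iM_i\,2^{-i/2}.$$
The right-hand side does not depend on $b$, and it is finite by~(\ref{eqn:M}).
\end{proof}

Applying~(\ref{eqn:escape}) to $h=\{o\}$ and $K=\Lambda_b$, and letting $b\to\infty$, we deduce
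\begin{equation}\label{eqn:positive}
\bP(\{o\}\mbox{ is the only trap containing }o)>0.
\end{equation}

\subsection*{From positive probability to probability one}

\begin{prop}\label{prop:maximal}
Almost surely, every vertex belongs to finitely many traps.
\end{prop}

\begin{proof}
Let $\{o\}=A_0\subset A_1\subset\cdots$ be the traps containing $o$, let $J\leq\infty$ be the last index, and write $\beta_j=\beta_{A_j}$. Let $\Fr_j$ be generated by the sequence of nests $(A_0,\ldots,A_{j\wedge J})$. Its atoms in $\{J\geq j\}$ have the form $\{h\mbox{ is a trap}\}$, so Proposition~\ref{prop:ust}~(i) applies conditionally on $\Fr_j$. We first show that
\begin{equation}\label{eqn:explosion}
\bP\Big(J=\infty,\ \sum_j\frac1{\beta_j}<\infty\Big)=0.
\end{equation}

Fix a finite set $K\ni o$, and let $J_K$ be the last $j$ with $A_j\subset K$. On $\{J_K\geq j\}$, Lemma~\ref{lem:chain} gives $N(K^c,A_j)\leq N(K^c,\{o\})$. On this event we thus have, by~(\ref{eqn:conduct}) and~(\ref{eqn:escape}),
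$$\bP(J_K=j\,|\,\Fr_j)=\frac{\varphi_K(A_j)}{\beta_j},\qquad\varphi_K(A_j)\leq\bE[N(K^c,\{o\})\,|\,\Fr_j].$$
The last expression is a nonnegative martingale with mean $\varphi_K(\{o\})\leq4$. The probability that it ever exceeds $M$ is at most $4/M$. Splitting according to the value of $J_K$, we get, for $n\geq0$ and $\delta>0$,
$$\bP\Big(J_K\geq n,\ \sum_{l=n}^{J_K}\frac1{\beta_l}\leq\delta\Big)\leq\frac4M+\sum_{j\geq n}\bE\Big[\frac M{\beta_j};\ J_K\geq j,\ \sum_{l=n}^j\frac1{\beta_l}\leq\delta\Big]\leq\frac4M+M\delta.$$
Letting successively $K\uparrow\Z^2$, $n\to\infty$, $\delta\to0$ and $M\to\infty$ proves~(\ref{eqn:explosion}).

A given edge $e$ is the exit of at most one $A_j$. If $e\in\partial_EA_j$, it is the exit of $A_j$ with conditional probability $1/\beta_j$. So the sum of $1/\beta_j$ over the indices $j$ with $e\in\partial_EA_j$ has mean at most 1. In view of~(\ref{eqn:explosion}), almost surely on $\{J=\infty\}$, no edge belongs to $\partial_EA_j$ for all large $j$. This means that $\bigcup_jA_j=\Z^2$.

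Up to a null set, $\{J=\infty\}$ is therefore the event that every finite set is contained in a trap. This event is translation invariant, so its probability is 0 or 1. By~(\ref{eqn:positive}), it is 0.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
As in~\cite{RaySen}, construct the walk from the weights by choosing at each step the exit of the last set $B_k$. By induction, all the sets of the list are traps. A given history is the event that $B_0,\ldots,B_k$, with prescribed nest structures, are traps and that $B_0,\ldots,B_{k-1}$ have prescribed exits. By Proposition~\ref{prop:ust}~(i), the next edge is then uniform in $\partial_EB_k$, so this process is the loop contracting random walk. Each time a vertex belongs to the last set, this set is a strictly larger trap than the previous time. By Proposition~\ref{prop:maximal}, this happens finitely often.
\end{proof}

\subsection*{Proof of the corollary}

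By Proposition~\ref{prop:maximal}, the maximal traps form almost surely a partition $\Pi$ of $\Z^2$ into finite sets. If $x\in h\in\Pi$, then $h\in\Pi_K$ for every finite $K\supset h$. By Lemma~\ref{lem:edmonds}, the edges of $T_K$ with tail in $h$ do not depend on such a $K$. This proves Corollary~\ref{cor:limit}. The limit $T$ consists of the exits of the maximal traps and of a spanning tree in each of them. \qed

\section{Proof of connectedness and one-endedness}\label{sec:ends}

We use two results on infinite graphs. On a connected recurrent graph, the free and wired uniform spanning forests coincide and are almost surely connected (cf.~\cite{BLPS}); this defines the uniform spanning tree. If the graph is moreover a unimodular random rooted graph, van Engelenburg and Hutchcroft~\cite{vEH} proved that this tree has almost surely the same number of ends as the graph. We apply these results to the dual of the quotient graph.

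\begin{proof}[Proof of Theorem~\ref{thm:ends}]
Choose a spanning tree of each finite connected subset of $\Z^2$, by a deterministic rule that commutes with translations. Let $F$ be the union of the trees chosen for the traps of $\Pi$. Let $T'$ be the union of $F$ and of the exits of these traps, without orientation. Both $T$ and $T'$ are obtained from the same locally finite forest on $\Pi$ by replacing each vertex with a finite tree. It is therefore enough to prove that $T'$ is connected and has one end.

Let $D$ be the dual lattice without the edges that cross $F$, and let $T^*\subset D$ be the set of dual edges that do not cross $T'$. The graph $D$ is connected, because one can walk around each of the finite trees of $F$. It has one end: the maximal traps meeting a box have a finite connected union, and the outer edge boundary of this union is dual to a circuit of $D$ around the box. As a subgraph of the square lattice, $D$ is recurrent. Its law is translation invariant, so it is unimodular when rooted at the face $0$.

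We claim that, given $D$, the graph $T^*$ is its uniform spanning tree. Define $D_b$ and $T^*_b$ from $\Pi_{\Lambda_b}$ in the same way, as subgraphs of the grid $\{|z|\leq2^b\}$. By Proposition~\ref{prop:ust} and (Duality), $T^*_b$ is a uniform spanning tree of $D_b$, given $D_b$. By Proposition~\ref{prop:maximal}, $(D_b,T^*_b)$ almost surely coincides with $(D,T^*)$ on any bounded region for $b$ large.

Let $I$ be a finite set of edges of $D$, and let $D'$ be a finite connected induced subgraph of $D$ containing $I$. For large $b$, Rayleigh's monotonicity principle places the probability that $I$ lies in the uniform spanning tree of $D_b$ between the corresponding probabilities for $D'$ with wired and with free boundary (cf.~\cite{BLPS}). As $D'$ increases to $D$, both bounds tend to the probability that $I$ lies in the uniform spanning tree of $D$. The claim follows by bounded convergence, after multiplying by an arbitrary function of finitely many edges of $D_b$.

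By the results quoted above, $T^*$ is almost surely a spanning tree of the dual lattice with one end. If $T'$ were disconnected, the edge boundary of one of its components would give a cycle or a bi-infinite path in $T^*$. If $T'$ contained a bi-infinite path, this path would disconnect $T^*$. Hence $T'$ is connected and has one end.
\end{proof}

\subsection*{Concluding remarks}

Dimension two is the lowest in which the walk is transient. On $\Z$, the length of the list is a reflected simple random walk, so the walk is recurrent.

The proof gives no rate. It shows that the largest trap containing $o$ is finite, but it does not bound the tail of its diameter, because we do not control the lengths of the periods. We expect a power law. A bound of the form $p_{s+C}\leq p_s/2$, uniform in $s$, would be a natural first step.

Finally, the lack of memory is essential to Proposition~\ref{prop:ust}. The law of the minimal arborescence depends on that of the weights~\cite{RaySen}, and we do not know whether Corollary~\ref{cor:limit} holds for every continuous distribution.

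\end{document}
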